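\documentclass[12pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate,hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Div}{Div}
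\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Dimension reduction for functionals on $\cA$-free fields:\\ the $\Gamma$-limit and when it is local}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the thin-film $\Gamma$-limit, for weak convergence in $L^p$, of nonconvex integral functionals subject to a first order differential constraint of constant rank. The only further assumption on the operator is that the constraint surviving in the plane of the film also has constant rank. The limit is given by a cell formula on a slab. An algebraic criterion decides whether it is a local functional for every energy density; for non-elliptic operators, this happens only when the limit reduces to a convexification. Solenoidal $N\times M$ matrix fields have this property if and only if $M\leq N-1$. For gradients, we obtain the nonlocality conjectured by Bouchitt\'e, Fonseca and Mascarenhas.
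\end{abstract}

\section{Introduction}

We consider the energy per unit thickness of a thin film,
\[
G_\eps(v):=\frac1\eps\int_{\omega\times(0,\eps)} g\big(y',v(y)\big)\,dy,
\]
for $\RR^d$-valued fields that satisfy $\cA v=0$ in the sense of distributions, and we ask for its limit as $\eps\to0^+$. The operator and its symbol are
\[
\cA=\sum_{k=1}^N A_k\partial_k,\qquad \bA(\xi):=\sum_{k=1}^N\xi_kA_k,\qquad A_k\in\RR^{l\times d}.
\]
The model cases are $\cA=\Div$ on $\RR^{N\times M}$, acting on columns, and $\cA=\curl$ on $\RR^{M\times N}$, acting on rows. Throughout, $N\geq2$, $1<p<\infty$, $\omega\subset\RR^{N-1}$ is nonempty, open and bounded, $I:=(0,1)$, $\Omega:=\omega\times I$ and $x=(x',t)$. Stretching the film to unit thickness leads to
\[
F_\eps(u):=\begin{cases}\int_\Omega f(x,u)\,dx&\text{if }u\in\cU_\eps,\\ +\infty&\text{if }u\in L^p(\Omega;\RR^d)\setminus\cU_\eps,\end{cases}
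\]
where
\[
\cU_\eps:=\{u\in L^p(\Omega;\RR^d)\mid \cA_\eps u=0\},\qquad
\cA_\eps:=\sum_{k<N}A_k\partial_k+\tfrac1\eps A_N\partial_t .
\]
The density may depend on all of $x$. With a constant $c>0$, we require
\begin{align}
&f:\Omega\times\RR^d\to\RR\text{ is a Carath\'eodory function},\tag{f:0}\label{f0}\\
&|f(x,\mu)|\leq c|\mu|^p+c,\tag{f:1}\label{f1}\\
&f(x,\mu)\geq \tfrac1c|\mu|^p-c,\tag{f:2}\label{f2}
\end{align}
together with {\sc Murat}'s condition \cite{Mu}
\begin{equation}\tag{A:1}\label{A1}
\rank\bA(\xi)=r\geq1\quad\text{for all }\xi\in\RR^N\setminus\{0\}.
\end{equation}
By $\Gamma\text{-}\liminf F_\eps(u)$ and $\Gamma\text{-}\limsup F_\eps(u)$ we mean the infima of $\liminf F_\eps(u_\eps)$ and $\limsup F_\eps(u_\eps)$ over all families $u_\eps\wto u$ in $L^p$. Their common value, if they agree, is the $\Gamma$-limit. As in \cite{KK}, a functional is called \emph{local} if, wherever it is finite, it equals $\int_\Omega V(x,u(x))\,dx$ for some density $V$.

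For solenoidal vector fields, {\sc Kr\"omer} \cite{Kr} proved that the $\Gamma$-limit is $\int_\Omega f^{**}(x,u)\,dx$ on the set $\{\partial_tu^N=0\}$, with $f^{**}$ the convex envelope. He noted that his proof extends to $\Div$ for $M\leq N-1$, and he expected some quasiconvex envelope to appear for $M\geq N$. General operators were studied by {\sc Kreisbeck} and {\sc Rindler} \cite{KR}. Under \eqref{A1}, an extension property and an antisymmetry relation for the $A_k$, they bounded the limit from above and below by local functionals. This identifies the limit when the two bounds agree. Whether it is local in general was left open.

For gradients, the theory goes back to {\sc Le Dret} and {\sc Raoult} \cite{LR}. {\sc Bouchitt\'e}, {\sc Fonseca} and {\sc Mascarenhas} \cite{BFM} kept track of the full Cosserat vector, as weak convergence of $u_\eps$ does. They represented the limit for homogeneous densities by a cell formula and conjectured that it can be nonlocal. Nonlocal limits have been found in the presence of higher order perturbations \cite{DFL} and of oscillating heterogeneities \cite{KK}. To our knowledge, the conjecture itself, which is recorded as open in \cite{KK}, has not been settled.

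To state our results, let $K:=\ker A_N$. For $\xi'\in\RR^{N-1}\setminus\{0\}$, let $Z(\xi')$ be the largest subspace $Z\subset\RR^d$ with $\bA(\xi',0)Z\subset A_NZ$. It consists of the amplitudes that can oscillate in direction $\xi'$ on scales much larger than $\eps$. We assume that
\begin{equation}\tag{A:2}\label{A2}
\dim Z(\xi')\text{ does not depend on }\xi'\in\RR^{N-1}\setminus\{0\}.
\end{equation}
This holds for all operators admitted in \cite{KR}, for all operators with surjective symbol or with constant rank over $\CC$, and whenever $N=2$ (Lemma~\ref{lem:A2}). Without it, our representation can fail (Remark~\ref{rem:A2}).

The limit states are
\[
\cU_0:=\{u\in L^p(\Omega;\RR^d)\mid \dist_{L^p}(u,\cU_\eps)\to0\text{ as }\eps\to0^+\}.
\]
Lemma~\ref{lem:U0} describes this space by differential equations in all standard cases. The profiles $u(x',\cdot)$ of its elements lie in
\[
X:=\{U\in L^p(I;\RR^d)\mid A_NU\text{ is constant}\}.
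\]
Let $\cW$ be the set of $\cA$-free fields $w=w(y,t)$ on the slab $\RR^{N-1}\times I$ that are $(0,L)^{N-1}$-periodic in $y$ for some $L>0$, are $p$-integrable on a period cell, and satisfy $\langle w(\cdot,t)\rangle=0$ for a.e.\ $t$. Here $\langle\cdot\rangle$ is the mean with respect to $y$. We put
\begin{equation}\label{cell}
\Phi(x',U):=\inf_{w\in\cW}\int_I\big\langle f\big(x',t,U(t)+w(\cdot,t)\big)\big\rangle\,dt,\qquad U\in X.
\end{equation}

\begin{thm}\label{thm:main}
Assume \eqref{f0}--\eqref{f2}, \eqref{A1} and \eqref{A2}. Then $\Gamma\text{-}\lim F_\eps$ exists and equals
\[
F_0(u):=\begin{cases}\int_\omega\Phi\big(x',u(x',\cdot)\big)\,dx'&\text{if }u\in\cU_0,\\ +\infty&\text{otherwise.}\end{cases}
\]
\end{thm}

If $K=\{0\}$, limit states do not depend on $t$ and $F_0$ is trivially local. Otherwise, locality is decided by the two cones
\[
\Lambda:=\bigcup_{\xi\neq0}\ker\bA(\xi)\quad\subset\quad\Lambda_0:=\bigcup_{\xi'\neq0}Z(\xi').
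\]

\begin{thm}\label{thm:dich}
Assume \eqref{A1}, \eqref{A2} and $K\neq\{0\}$.
\begin{enumerate}[(i)]
\item If $\Lambda_0=\Lambda$, then $\Lambda$ is a linear space, and for every $f$ with \eqref{f0}--\eqref{f2},
\[
F_0(u)=\int_\Omega f^\Lambda(x,u)\,dx\quad\text{for }u\in\cU_0 .
\]
Here $f^\Lambda(x,\cdot)$ is obtained by convexifying $f(x,\cdot)$ on each affine space $\mu+\Lambda$.
\item If $\Lambda_0\neq\Lambda$, then $F_0$ is not local for a three-well potential $f$ independent of $x$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
\begin{enumerate}[(i)]
\item For $\cA=\Div$ on $\RR^{N\times M}$, Theorem~\ref{thm:main} holds for every $M$, with $\cU_0=\{\partial_tu^N=0\}$, where $u^N$ is the last row of $u$. The limit is local for every $f$ if and only if $M\leq N-1$, and then its density is $f^{**}$.
\item For $\cA=\curl$ on $\RR^{M\times N}$ with $M\geq2$, there are densities independent of $x$ for which the limit is not local.
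\end{enumerate}
\end{cor}

The case $M=1$ of (i) is the main theorem of \cite{Kr}. For $M\geq N$, no pointwise envelope of $f$ can describe the limit in general. Part (ii) confirms the conjecture of \cite{BFM}.

Locality can also be decided for a large class of individual densities. Let
\[
\cQ_\cA f(x,\mu):=\inf_v\int_{(0,1)^N}f(x,\mu+v(y))\,dy,\qquad
\cQ_0f(x,\mu):=\inf_z\,\langle f(x,\mu+z)\rangle .
\]
The first infimum is over smooth, $\ZZ^N$-periodic, $\cA$-free $v$ with mean zero. The second is over $\ZZ^{N-1}$-periodic $z\in L^p_{\rm loc}(\RR^{N-1};\RR^d)$ with mean zero and Fourier coefficients $\hat z(\xi')\in Z(\xi')+iZ(\xi')$. For instance, $\cQ_0f=f^{**}$ if $\cA=\Div$. A point $\mu^*$ is \emph{exposed} for $f:\RR^d\to\RR$ if some affine function $\ell\leq f$ agrees with $f$ exactly at $\mu^*$.

\begin{thm}\label{thm:single}
In the situation of Theorem~\ref{thm:main}, let $f$ be independent of $x$, and suppose that each affine space $\mu+K$ contains an exposed point. Then $F_0$ is local if and only if $\cQ_0f=\cQ_\cA f$, and in this case its density is $\cQ_\cA f$.
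\end{thm}

The hypothesis holds if $K\neq\{0\}$ and $f$ agrees, outside a ball, with a strictly convex minorant. Optimality of $\cQ_\cA f$ under an a priori locality assumption is also discussed in \cite{KR}. With locality understood as above, some hypothesis on $f$ is needed (Remark~\ref{rem:exposed}).

The difficulty pointed out in \cite{Kr} is that admissible sequences cannot be cut off in direction $t$. Proposition~\ref{prop:ex} shows that this obstruction is real. What remains possible is cutting off in $x'$, and this is our main tool (Lemma~\ref{lem:loc}). To prove it, we split a field at in-plane frequencies of order $1/\eps$. For the low frequencies, the constraint is an ordinary differential equation in $t$, which we solve. The high frequencies can be cut off in $t$ and then projected on a torus. Section~\ref{sec:ex} treats locality and the cell problem, and the proof of Theorem~\ref{thm:main} is completed in Section~\ref{sec:bounds}.

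\section{Preliminary observations}

Unless stated otherwise, \eqref{f0}--\eqref{f2}, \eqref{A1} and \eqref{A2} are assumed from now on. A family of functions $v$ on a bounded set is $p$-equiintegrable if the functions $|v|^p$ are equiintegrable. We use the following standard facts; see \cite{FL,FM} for the first three and \cite{Gr} for the last.
\begin{itemize}
\item[(E1)] The images of a $p$-equiintegrable family under linear operators that are uniformly bounded in $L^p$ and $L^{2p}$ form a $p$-equiintegrable family. Within such a family, smallness in $L^q$ for some $q<p$ implies smallness in $L^p$.
\item[(E2)] Let $g$ be a Carath\'eodory function with $|g(x,\mu)|\leq h(x)+c|\mu|^p$, $h\in L^1$, and let $(v_j)$ be $p$-equiintegrable. Adding an $L^p$-null sequence to $v_j$ changes $\int g(x,v_j)\,dx$ by $o(1)$. If $(v_j)$ generates the Young measure $\nu$, these integrals tend to $\iint g(x,\mu)\,d\nu_x(\mu)\,dx$.
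\item[(E3)] Every bounded sequence in $L^p$ has a subsequence $(z_j)$ for which there is a $p$-equiintegrable $(\tilde z_j)$ with $z_j-\tilde z_j\to0$ in $L^q$ for all $q<p$.
\item[(M)] If $|\partial^\alpha m(\xi)|\leq c_\alpha|\xi|^{-|\alpha|}$ for all $\alpha$, then $m(\lambda_1\xi',\lambda_2\xi_N)$ is a Fourier multiplier on periodic $L^s$, $1<s<\infty$, with a bound independent of $\lambda_1,\lambda_2>0$. This follows from Mikhlin's theorem, the invariance of multiplier norms under linear changes of variables, and transference.
\end{itemize}
Cubes $Q\subset\RR^{N-1}$ are open and parallel to the axes. We write $\cU^\#_\eps(Q)$ for the set of $u\in L^p(Q\times I;\RR^d)$ whose periodic extension in $x'$ is $\cA_\eps$-free in $\RR^{N-1}\times I$. Let $\bP(\xi)$ be the orthogonal projection onto $\ker\bA(\xi)$. By \eqref{A1}, $\bP(\xi)$ and the pseudoinverse $\bA(\xi)^\dagger$ are smooth for $\xi\neq0$, and $\Id-\bP=\bA^\dagger\bA$. Regarding functions on $Q\times I$ as periodic in all $N$ variables, we let $P_\eps$ be the multiplier with symbol $\bP(\eps\xi',\xi_N)$, as in \cite{FM,KR}. It maps into $\cU_\eps^\#(Q)$ and is bounded in $L^s$ uniformly in $\eps$, by (M).

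\medskip
We first bring the constraint into a normal form. After linear changes of coordinates in $\RR^d$ and $\RR^l$, we have $u=(a,b)\in\RR^r\times\RR^{d-r}$ and
\[
A_N=\begin{pmatrix}\Id&0\\0&0\end{pmatrix},\qquad
\bA(\xi',0)=\begin{pmatrix}B(\xi')&C(\xi')\\ D(\xi')&E(\xi')\end{pmatrix},\qquad K=\{a=0\}.
\]

\begin{lem}\label{lem:nf}
Under \eqref{A1} alone, $E=0$, $DB^jC=0$ for all $j\geq0$, and
\[
Z(\xi')=\cN(\xi')\times\RR^{d-r},\qquad\text{where }\cN(\xi'):=\bigcap_{j\geq0}\ker D(\xi')B(\xi')^j .
\]
\end{lem}

\begin{proof}
For large $\zeta\in\RR$, the block $\zeta+B$ of $\bA(\xi',\zeta)$ already has rank $r$, so $E-D(\zeta+B)^{-1}C=0$. Expanding in powers of $1/\zeta$ gives the first two claims. Hence $\cN$ contains $\im C$, is invariant under $B$ and is annihilated by $D$. This shows $\cN\times\RR^{d-r}\subset Z(\xi')$. Conversely, the projection $Y$ of $Z(\xi')$ onto the first factor satisfies $DY=0$ and $BY\subset Y+\im C$. By induction, $DB^jY=0$ for all $j$.
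\end{proof}

In particular, $K\subset Z(\xi')$ and $\Lambda_0+K=\Lambda_0$. Since $\ker\bA(\xi',\zeta)\subset Z(\xi')$ by definition, we indeed have $\Lambda\subset\Lambda_0$. Let $\cB,\cC,\cD$ be the operators in $x'$ with symbols $B,C,D$. Then $\cA_\eps u=0$ reads
\begin{equation}\label{sys}
\partial_ta+\eps\cB a+\eps\cC b=0,\qquad\cD a=0 .
\end{equation}
We abbreviate ``$\cD\cB^ja=0$ for all $j\geq0$'' by $\cL a=0$. Lemma~\ref{lem:nf} gives $\cL\cC b=0$ for every $b$. Applying $\cD\cB^j$ to the first equation in \eqref{sys}, we see by induction that every solution satisfies $\cL a=0$. The condition on $z=(a,b)$ in the definition of $\cQ_0$ is also just $\cL a=0$.

\begin{lem}\label{lem:A2}
Under \eqref{A1}, each of the following implies \eqref{A2}:
\begin{enumerate}[(i)]
\item $A_N$ is surjective, or $N=2$;
\item $\rank\bA(\xi',\zeta)=r$ for all $\xi'\in\RR^{N-1}\setminus\{0\}$ and $\zeta\in\CC$;
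\item the antisymmetry relation of \cite{KR}: the nonzero rows of $A_N$ are linearly independent, and $A_kA_N^\dagger A_m=-A_mA_N^\dagger A_k$ for $k,m<N$.
\end{enumerate}
\end{lem}

\begin{proof}
If $A_N$ is surjective, $Z(\xi')=\RR^d$. For $N=2$, use that $Z(s\xi')=Z(\xi')$ for $s\neq0$.

For (ii), we argue as in the Hautus test of control theory. The space $\cR:=\sum_j\im B^jC\subset\cN$ is invariant under $B$. If $\cR\neq\cN$, then $B$ has an eigenvalue $-\zeta\in\CC$ on the complexification of $\cN/\cR$. The map $(a,b)\mapsto(\zeta+B)a+Cb$ from $\cN_\CC\times\CC^{d-r}$ to $\cN_\CC$ is then not onto. Its kernel has dimension larger than $d-r$, contradicting (ii). So $\cR=\cN$. As $\dim\cR$ is lower and $\dim\cN$ is upper semicontinuous in $\xi'$, both are locally constant, and \eqref{A2} follows.

In case (iii), let $a$ consist of the nonzero rows of $A_Nu$, and let $b$ be the orthogonal projection of $u$ onto $K$. The relation then gives $B^2=0$ and $DB=0$. Thus $\zeta+B$ is invertible for $\zeta\neq0$, and (ii) holds.
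\end{proof}

For a cube $Q$, let $\Pi$ be the multiplier on $Q$-periodic functions of $x'$ whose symbol is the orthogonal projection onto $\cN(\xi')$, with $\Pi(0):=\Id$. By \eqref{A2} and (M), it is a bounded projection in $L^s$, $1<s<\infty$, onto the periodic solutions of $\cL a=0$. The algebraic identity in the next proof is of the kind used in \cite{Ra}.

\begin{lem}\label{lem:Pi}
There are a scalar elliptic operator $\kappa(\partial')$ and a matrix operator $\cM$, homogeneous of the same order and with constant coefficients, such that $\kappa(\partial')(\Id-\Pi)=\cM$, and $\cM a=0$ on every open set where $\cL a=0$. If $\eta\in C_c^\infty(Q)$ and $\cL a=0$ in $Q$, then
\begin{equation}\label{comm}
\|(\Id-\Pi)(\eta a)\|_{W^{1,p}(Q)}\leq c_\eta\|a\|_{L^p(Q)} .
\end{equation}
\end{lem}

\begin{proof}
The homogeneous polynomial matrix $H(\xi'):=\sum_{j<r}|\xi'|^{2(r-1-j)}(DB^j)^TDB^j$ is symmetric with kernel $\cN(\xi')$, so it has constant rank $k$ for $\xi'\neq0$. If $k=0$, then $\Pi=\Id$ and we take $\cM=0$. Otherwise its characteristic polynomial is $\lambda^{r-k}(\lambda^k+c_1\lambda^{k-1}+\dots+c_k)$, where $\kappa:=c_k$ has no zero $\xi'\neq0$. The second factor annihilates $H$ on $\im H$, so
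\[
\kappa\,(\Id-\Pi)=-(H^{k-1}+c_1H^{k-2}+\dots+c_{k-1})H .
\]
The right-hand side defines $\cM$. If $\cL a=0$, then $\cM(\eta a)=[\cM,\eta]a$, and this commutator has lower order than $\kappa(\partial')$. Since $(\Id-\Pi)(\eta a)$ has mean zero, (M) yields \eqref{comm}.
\end{proof}

\begin{lem}\label{lem:U0}
Let $\cU_0^*:=\{(a,b)\in L^p(\Omega;\RR^d)\mid\partial_ta=0,\ \cL a=0\}$.
\begin{enumerate}[(i)]
\item If $u=(a,b)\in L^p(Q\times I;\RR^d)$ and its periodic extension in $x'$ satisfies $\partial_ta=0$ and $\cL a=0$, then $\dist(u,\cU_\eps^\#(Q))\to0$.
\item If $\eps_j\to0$, $u_j\in\cU_{\eps_j}$ and $u_j\wto u$ in $L^p$, then $u\in\cU_0$. Moreover, $\cU_0\subset\cU_0^*$.
\item $\cU_0=\cU_0^*$ if $D=0$, or if $B=0$, or if $\bar\omega\subset\lambda\omega$ for all $\lambda>1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By density, we may assume that $u$ is a trigonometric polynomial in $x'$. On the finite-dimensional space determined by its frequencies, $e^{-\eps t\cB}$ is well defined and preserves the condition $\cL a=0$. Thus
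\begin{equation}\label{duh}
a_\eps(t):=e^{-\eps t\cB}a-\eps\int_0^te^{-\eps(t-\tau)\cB}\cC b(\tau)\,d\tau
\end{equation}
gives a solution $(a_\eps,b)$ of \eqref{sys}, and $a_\eps\to a$.

(ii) Passing to the limit in \eqref{sys} and in $\cL a_j=0$ shows $u\in\cU_0^*$. In particular $\cU_0\subset\cU_0^*$. The space $\cU_0$ is linear and closed, hence weakly closed. By (i), applied on a cube containing $\omega$, it contains all fields $(0,b)$.

Given $v\in\cU_{\eps_0}$ and $0<\lambda<1$, the field $\int_0^{1-\lambda}v(x',s+\lambda t)\,ds$ belongs to $\cU_{\lambda\eps_0}$. It converges in $L^p$ to $\bar v:=\int_Iv\,dt$ as $\lambda\to0$, so $\bar v\in\cU_0$. Therefore $\bar u_j\in\cU_0$, and $\bar u\in\cU_0$ in the limit. Finally, $u-\bar u$ has the form $(0,b)$.

(iii) It suffices to consider $(a,0)\in\cU_0^*$. If $D=0$, extend $a$ by zero and use (i). If $B=0$, then $(a,0)\in\cU_\eps$ for all $\eps$.

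In the third case, dilation allows us to assume $\cL a=0$ near $\bar\omega$. Take a cube $Q\supset\bar\omega$ and $\eta\in C_c^\infty(Q)$ supported in the domain of $a$, with $\eta=1$ near $\bar\omega$. By (i), $(\Pi(\eta a),0)\in\cU_0$. Near $\bar\omega$, the remainder $h:=(\Id-\Pi)(\eta a)$ satisfies $\cL h=0$ and $\kappa(\partial')h=0$. It is therefore real analytic, and $|\cB^jh|\leq c^{j+1}j!$ there. For small $\eps$, the series $h_\eps:=\sum_j(-\eps t)^j\cB^jh/j!$ converges, $(h_\eps,0)\in\cU_\eps$, and $h_\eps\to h$.
\end{proof}

The extension property assumed in \cite{KR} says that periodic fields as in (i) are dense in $\cU_0^*$. So it also implies $\cU_0=\cU_0^*$, but we do not need it.

\begin{lem}[localization]\label{lem:loc}
Let $Q$ be a cube and $\eps_j\to0^+$. Suppose that $\cA_{\eps_j}u_j=0$ in $Q\times I$ and $u_j\wto0$ in $L^p(Q\times I;\RR^d)$. Let $(\tilde u_j)$ be $p$-equiintegrable with $\tilde u_j-u_j\to0$ in $L^q$ for some $q\in(1,p)$. Then for every measurable $O\subset Q$,
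\[
\dist_{L^p}\big(\one_O(x')\,\tilde u_j,\ \cU^\#_{\eps_j}(Q)\big)\to0 .
\]
\end{lem}

\begin{proof}
By equiintegrability, we may replace $\one_O$ by a function $\eta\in C_c^\infty(Q)$. We write $\eps=\eps_j$, $w_j:=\eta u_j$ and $\tilde w_j:=\eta\tilde u_j$. Then $\gamma_j:=\cA_\eps w_j=\bA(\nabla\eta,0)u_j$ is bounded in $L^p$.

Fix an even $\sigma\in C_c^\infty(\RR^{N-1})$ with $\sigma(\xi')=1$ for $|\xi'|\leq1$ and $\sigma(\xi')=0$ for $|\xi'|\geq2$. For $R\geq1$, let $S$ be the multiplier in $x'$ with symbol $\sigma(\eps\xi'/R)$. It is bounded in every $L^s$, uniformly in $\eps$ and $R$.

\smallskip\noindent\textbf{Step 1: Low frequencies.}
On trigonometric polynomials with frequencies $|\xi'|\leq2R/\eps$, the operators $\eps\cB$ and $\eps\cC$ have norm at most $cR$ in $L^s$, by Bernstein's inequality. Hence $e^{\eps t\cB}$ has norm at most $e^{cR}$ for $|t|\leq1$. For $w=(a,b)$, define
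\begin{gather*}
h(t):=e^{\eps t\cB}Sa(t)+\eps\int_0^te^{\eps\tau\cB}\cC Sb(\tau)\,d\tau,\qquad\bar h:=\int_Ih\,dt,\\
Tw:=Sw-\big(e^{-\eps t\cB}(h(t)-\Pi\bar h),\,0\big).
\end{gather*}
For fixed $R$, the linear operator $T$ is bounded in $L^s$, $1<s<\infty$, uniformly in $\eps$. The first component of $Tw$ is given by \eqref{duh} with the data $\Pi\bar h$ and $Sb$. Thus $Tw\in\cU^\#_\eps(Q)$.

Now let $w=w_j=(a_j,b_j)$, with corresponding function $h_j$. Then $\partial_th_j=\eps e^{\eps t\cB}S\gamma_j^+$, where $\gamma_j^+$ denotes the first $r$ components of $\gamma_j$. So $h_j-\bar h_j\to0$ in $L^p$. Since $\cC Sb_j$ lies in the range of $\Pi$, which is invariant under $S$ and $e^{\eps t\cB}$,
\[
(\Id-\Pi)\bar h_j=(\Id-\Pi)\int_Ie^{\eps t\cB}S(\Id-\Pi)a_j(t)\,dt .
\]
By \eqref{comm}, applied to the slices of $u_j$, this is bounded in $W^{1,p}(Q)$. Each of its Fourier coefficients tends to zero, because $a_j\wto0$ and $e^{\eps t\cB}S\to\Id$ uniformly in $t$ at any fixed frequency. Hence it tends to zero in $L^p$.

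We conclude that $(S-T)w_j\to0$ in $L^p$, and therefore $(S-T)\tilde w_j\to0$ in $L^q$. By (E1),
\begin{equation}\label{low}
(S-T)\tilde w_j\to0\quad\text{in $L^p$, for every fixed }R.
\end{equation}

\smallskip\noindent\textbf{Step 2: High frequencies.}
Let $\chi\in C_c^\infty(I;[0,1])$ and $Hw:=\chi(t)(\Id-S)w$, viewed as periodic in all variables. The function
\[
\eps\cA_\eps Hw_j=(\Id-S)\big(\dot\chi A_Nw_j+\eps\chi\gamma_j\big)
\]
contains only frequencies with $|\eps\xi'|\geq R$. At these frequencies,
\[
\bA(\eps\xi',\xi_N)^\dagger=R^{-1}m(\eps\xi'/R,\xi_N/R),
\]
where $m$ is a fixed smooth function that equals $\bA^\dagger$ outside the unit ball. Using $\Id-\bP=\bA^\dagger\bA$ and (M), we get
\[
\|(\Id-P_\eps)Hw_j\|_{L^p}\leq cR^{-1}(\|\dot\chi\|_\infty+\eps).
\]
It follows that $\limsup_j\|(\Id-P_\eps)H\tilde w_j\|_{L^q}\leq cR^{-1}\|\dot\chi\|_\infty$. The operators $(\Id-P_\eps)H$ are bounded in $L^p$ and $L^{2p}$ uniformly in both $j$ and $R$. So (E1) gives
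\begin{equation}\label{high}
\lim_{R\to\infty}\limsup_{j\to\infty}\|(\Id-P_\eps)H\tilde w_j\|_{L^p}=0\quad\text{for every fixed }\chi.
\end{equation}

\smallskip\noindent\textbf{Step 3: Conclusion.}
The field $v_j:=T\tilde w_j+P_\eps H\tilde w_j$ belongs to $\cU_\eps^\#(Q)$, and
\[
\tilde w_j-v_j=(\Id-S)\big((1-\chi)\tilde w_j\big)+(\Id-P_\eps)H\tilde w_j+(S-T)\tilde w_j .
\]
By equiintegrability, we can choose $\chi$ so that the first term is small in $L^p$ for all $j$ and $R$. We then choose $R$ according to \eqref{high} and use \eqref{low}.
\end{proof}

\section{A nonlocal example and the cell problem}\label{sec:ex}

Let $\mu,\mu^*\in\RR^d$ with $\mu^*-\mu\in K$. For measurable $J\subset I$, let $U_J:=\mu$ on $J$ and $U_J:=\mu^*$ on $I\setminus J$. Then $U_J\in X\subset\cU_\eps$ for all $\eps$. If $F_0$ is local, then
\begin{equation}\label{swap}
F_0(U_J)+F_0(U_{I\setminus J})=F_0(\mu)+F_0(\mu^*).
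\end{equation}
Testing locality with such layered states is an idea from \cite{Kr,KK}. The following potential is modelled on the one used in \cite{Kr} for the relaxation problem under the limit constraint.

\begin{ex}\label{ex}
Let $z\in\Lambda_0\setminus\Lambda$ and $\mu^*\in K\setminus\{0\}$, and put
\[
f(\mu):=\dist\big(\mu,\{z,-z,\mu^*\}\big)^p,\qquad
u_0(x):=\begin{cases}0&\text{if }t<\frac12,\\ \mu^*&\text{if }t>\frac12.\end{cases}
\]
\end{ex}

\begin{prop}\label{prop:ex}
In Example~\ref{ex}, even without \eqref{A2},
\[
\Gamma\text{-}\limsup F_\eps(0)=\Gamma\text{-}\limsup F_\eps(\mu^*)=0<\Gamma\text{-}\liminf F_\eps(u_0).
\]
\end{prop}

\begin{proof}
Clearly $F_\eps(\mu^*)=0$. Choose $\xi'$ with $z\in Z(\xi')$, and a real trigonometric polynomial $h$ with mean zero that is $L^p$-close to a square wave with values $\pm1$. By \eqref{duh}, each field $z_m(x):=h(m\,\xi'\cdot x')z$ belongs to $\cU_0$. If $m(\eps)\to\infty$ slowly enough, there are $u_\eps\in\cU_\eps$ with $u_\eps-z_{m(\eps)}\to0$ in $L^p$. Then $u_\eps\wto0$, and $F_\eps(u_\eps)$ tends to $|\Omega|$ times the mean of $f(hz)$. This is as small as we wish.

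Suppose that $\Gamma\text{-}\liminf F_\eps(u_0)=0$. By coercivity and a diagonal argument, there are $\eps_j\to0$ and $u_j\in\cU_{\eps_j}$ with $u_j\wto u_0$ and $\int_\Omega f(u_j)\,dx\to0$. Let $s_j(x)$ be a well nearest to $u_j(x)$, chosen measurably, so that $u_j-s_j\to0$ in $L^p$.

As $z\notin\Lambda\supset K$, there is a linear form $\ell$ with $\ell(z)=0$ and $\ell(\mu^*)=1$. The functions $\ell(s_j)$ take values in $\{0,1\}$ and converge weakly to $\one_{\{t>1/2\}}$, hence strongly. Therefore
\[
u_j-u_0=\vartheta_jz+\rho_j,\qquad\rho_j\to0\text{ in }L^p,\qquad|\vartheta_j|=\one_{\{t<1/2\}} .
\]
The set $\omega$ contains at least $c\,\eps_j^{1-N}$ disjoint cubes of side $\eps_j$, with $c>0$. We may thus pick one, $Q_j$, such that the mean of $|\rho_j|^p$ over $Q_j\times I$ tends to zero. Rescale $Q_j\times I$ to $(0,1)^N$, keeping the notation. Since $u_0$ is $\cA$-free,
\[
\bA(\nabla\vartheta_j)z=-\cA\rho_j\to0\quad\text{in }W^{-1,p}\big((0,1)^N\big).
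\]
The linear map $\xi\mapsto\bA(\xi)z$ is injective because $z\notin\Lambda$. So $\nabla\vartheta_j\to0$ in $W^{-1,p}$. Ne\v cas' inequality $\|\vartheta-\fint\vartheta\|_{L^p}\leq c\|\nabla\vartheta\|_{W^{-1,p}}$ shows that $\vartheta_j$ is asymptotically constant. This contradicts $|\vartheta_j|=\one_{\{t<1/2\}}$.
\end{proof}

The last step is the familiar rigidity of two incompatible states, cf.\ \cite{DPR}. We next show that such an example is available unless the wave cone is linear.

\begin{lem}\label{lem:alg}
Assume only \eqref{A1}. If $K\neq\{0\}$ and $\Lambda_0=\Lambda$, then $\Lambda$ is a linear space.
\end{lem}

\begin{proof}
We use induction on $N$. If $K\subset\ker\bA(\xi)$ for all $\xi$, then $\Lambda=K$ by constancy of the rank. This also covers symbols of rank zero, which may occur in the induction. Otherwise, fix $v=(0,b)\in K$ with $C(\cdot)b\not\equiv0$, and put
\[
Y:=\{\xi'\mid C(\xi')b=0\},\qquad W:=\{\bA(\eta)v\mid\eta\in\RR^N\}=\{(C(\eta')b,0)\mid\eta'\in\RR^{N-1}\}.
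\]
Then $Y\times\RR=\{\xi\mid\bA(\xi)v=0\}$ is a proper subspace of $\RR^N$. Let $\pi$ be the orthogonal projection onto $W^\perp$. We consider the symbol $\tilde\bA(\xi):=\pi\bA(\xi)$ on $Y\times\RR$ and mark the objects belonging to it by a tilde.

\emph{The rank of $\tilde\bA$ is constant.} For $0\neq\xi\in Y\times\RR$, differentiate $\bA(\xi+s\eta)\bP(\xi+s\eta)v=0$ at $s=0$. This gives $W\subset\im\bA(\xi)$, so $\rank\tilde\bA(\xi)=r-\dim W$.

\emph{We have $\Lambda\subset\tilde\Lambda$.} Let $w\in\Lambda$. Since $\Lambda+K=\Lambda$, for each $s>0$ there is a unit vector $\xi_s$ with $\bA(\xi_s)w=-s\bA(\xi_s)v\in W$. A cluster point $\xi$ as $s\to\infty$ satisfies $\bA(\xi)v=0$ and $\bA(\xi)w\in W$. Hence $w\in\tilde\Lambda$.

If $Y=\{0\}$, then $\tilde\Lambda=\tilde K=\{(C(\eta')b,\tilde b)\mid\eta'\in\RR^{N-1},\ \tilde b\in\RR^{d-r}\}$. This linear space is contained in $\Lambda_0=\Lambda$ by Lemma~\ref{lem:nf}, so it equals $\Lambda$. This settles in particular the case $N=2$.

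If $Y\neq\{0\}$, let $0\neq\xi'\in Y$. Differentiate $(DB^jC)(\xi'+s\eta')b=0$ at $s=0$. Since $C(\xi')b=0$, we obtain $C(\eta')b\in\cN(\xi')$, that is, $W\subset A_NZ(\xi')$. Consequently,
\[
\bA(\xi',0)\big(\tilde Z(\xi')+Z(\xi')\big)\subset A_N\tilde Z(\xi')+W+A_NZ(\xi')=A_N\big(\tilde Z(\xi')+Z(\xi')\big).
\]
By maximality, $\tilde Z(\xi')\subset Z(\xi')$. Altogether, $\tilde\Lambda_0\subset\Lambda_0=\Lambda\subset\tilde\Lambda\subset\tilde\Lambda_0$, so these sets coincide. As $\tilde K\supset K\neq\{0\}$, the induction hypothesis applies to $\tilde\bA$.
\end{proof}

We turn to the cell problem. Each $w\in\cW$ is determined by its period $L$ and by $w(L\,\cdot,\cdot)\in L^p((0,1)^N)$. By separability, the infimum in \eqref{cell} may be restricted to a fixed countable set $\{w_1=0,w_2,\dots\}\subset\cW$. Hence $x'\mapsto\Phi(x',u(x',\cdot))$ is measurable for $u\in\cU_0$, and it is integrable by \eqref{f1} and \eqref{f2}.

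For $w\in\cW$, the field $w^\eps(x):=w(x'/\eps,t)$ is $\cA_\eps$-free. On bounded sets, $(w^\eps)$ is $p$-equiintegrable and tends weakly to zero. It generates the Young measure given at $(x',t)$ by the distribution of $w(\cdot,t)$. By Lemma~\ref{lem:loc}, for every cube $Q$ and measurable $O\subset Q$,
\begin{equation}\label{cut}
\dist\big(\one_Ow^\eps,\cU^\#_\eps(Q)\big)\to0\quad\text{as }\eps\to0^+.
\end{equation}
In the next two statements, $g=g(t,\mu)$ satisfies \eqref{f0}--\eqref{f2}, and $\Phi_g(U)$ denotes \eqref{cell} with $g$ in place of $f$.

\begin{lem}\label{lem:test}
Let $Q$ be a cube, $\lambda_j>0$, and let $(z_j)$ be $p$-equiintegrable on $Q\times I$. Suppose that $\dist(z_j,\cU^\#_{\lambda_j}(Q))\to0$ and $\fint_Qz_j(x',\cdot)\,dx'\wto U\in X$ in $L^p(I;\RR^d)$. Then
\[
\liminf_{j\to\infty}\int_I\fint_Qg(t,z_j)\,dx'\,dt\geq\Phi_g(U).
\]
\end{lem}

\begin{proof}
By (E2), we may assume $z_j\in\cU^\#_{\lambda_j}(Q)$. The means $V_j:=\fint_Qz_j\,dx'$ then belong to $X$, and $(z_j-V_j)(\lambda_jy,t)$ belongs to $\cW$. Write $V_j=(\alpha_j,\beta_j)$ and $U=(\alpha,\beta)$, where $\alpha_j,\alpha\in\RR^r$.

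\smallskip\noindent\textbf{Step 1.} If $V_j\to U$ strongly, we may replace $z_j$ by $U+z_j-V_j$, and the claim follows from the definition of $\Phi_g$.

\smallskip\noindent\textbf{Step 2.} We show that $\Phi_g(\alpha,\cdot)$ is convex. Let $U_i=(\alpha,\beta^i)\in X$ and $v_i\in\cW$ for $i=1,2$. Split the unit cube of $\RR^{N-1}$ into measurable sets $O_1,O_2$, and put $z_\eps:=\sum_i\one_{O_i}(U_i+v_i^\eps)$. By Lemma~\ref{lem:U0}(i) and \eqref{cut}, its distance to $\cU^\#_\eps$ tends to zero. By dominated convergence in $t$, its means in $x'$ converge strongly to $\sum_i|O_i|U_i$. Step 1 and (E2) give
\[
\Phi_g\Big(\sum_i|O_i|U_i\Big)\leq\sum_i|O_i|\int_I\big\langle g(t,U_i+v_i)\big\rangle\,dt .
\]
Taking the infimum over $v_1$ and $v_2$ proves convexity.

\smallskip\noindent\textbf{Step 3.} The convex functional $\Phi_g(\alpha,\cdot)$ is bounded on bounded subsets of $L^p(I;\RR^{d-r})$. It is therefore continuous and weakly lower semicontinuous. In the general case, $\alpha_j\to\alpha$ and $\beta_j\wto\beta$. After replacing $z_j$ by $z_j-(\alpha_j-\alpha,0)$, the $j$th integral is at least $\Phi_g(\alpha,\beta_j)$, and the claim follows.
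\end{proof}

\begin{prop}\label{prop:bounds}
For every $U\in X$,
\[
\int_I\cQ_0g(t,U(t))\,dt\ \leq\ \Phi_g(U)\ \leq\ \int_I\cQ_\cA g(t,U(t))\,dt .
\]
If $g$ and $U$ do not depend on $t$, then $\Phi_g(U)=\cQ_0g(U)$.
\end{prop}

\begin{proof}
Almost every slice of a field in $\cW$ has mean zero and satisfies $\cL a=0$. After rescaling the period, it is admissible for $\cQ_0$. This gives the first inequality. If $g$ and $U$ are independent of $t$ and $z$ is admissible for $\cQ_0$, then Lemma~\ref{lem:U0}(i) allows us to apply Lemma~\ref{lem:test} to the constant sequence $U+z$. This gives the last assertion.

For the second inequality, let $\delta>0$. The infimum defining $\cQ_\cA$ can be restricted to a countable set containing $0$. By monotone convergence, there are finitely many admissible $v_i$ and a measurable partition $(J_i)$ of $I$ with
\[
\sum_i\int_{J_i}\int_{(0,1)^N}g\big(t,U(t)+v_i(y)\big)\,dy\,dt\leq\int_I\cQ_\cA g(t,U(t))\,dt+\delta .
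\]
Let $z_m(x):=U(t)+\sum_i\one_{J_i}(t)v_i(mx)$ on $(0,1)^N$. For $\chi\in C_c^\infty(I)$, we have $\cA(\chi v_i(m\,\cdot))=\dot\chi A_Nv_i(m\,\cdot)\wto0$ in $L^p$. The multiplier $\bA^\dagger$ has order $-1$ and is thus compact on periodic $L^p$. Hence $(\Id-P_1)(\chi v_i(m\,\cdot))\to0$ in $L^p$. Approximating each $\one_{J_i}$ by such $\chi$, we find $\dist(z_m,\cU_1^\#)\to0$. Now apply Lemma~\ref{lem:test} with $\lambda_m=1$, and (E2).
\end{proof}

The remaining proofs in this section take Theorem~\ref{thm:main} for granted. Its proof in Section~\ref{sec:bounds} does not use them.

\begin{proof}[Proof of Theorem~\ref{thm:dich}]
(i) By Lemma~\ref{lem:alg}, $\Lambda=\Lambda_0$ is linear. The fields admissible for $\cQ_0$ take values in this space, so $\cQ_0f\geq f^\Lambda$ by Jensen's inequality. On the other hand, $\cQ_\cA f\leq f$ is convex along every direction in $\Lambda$ \cite[Proposition~3.4]{FM}, so $\cQ_\cA f\leq f^\Lambda$. Proposition~\ref{prop:bounds} yields the claim.

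(ii) In Example~\ref{ex}, we have $F_0\geq0$, and Proposition~\ref{prop:ex} contradicts \eqref{swap} with $\mu=0$ and $J=(0,\frac12)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For $\Div$, we have $a=u^N$, $D=0$ and $Z(\xi')=\RR^{N\times M}$, while $\Lambda$ consists of the matrices of rank at most $N-1$. So $\Lambda=\Lambda_0$ if and only if $M\leq N-1$. The space $\cU_0$ is identified in Lemma~\ref{lem:U0}(iii).

For $\curl$, $b$ is the last column, $B=0$ and $\cN(\xi')=\{v\otimes\xi'\mid v\in\RR^M\}$, while $\Lambda$ consists of the matrices of rank at most one. Thus \eqref{A2} holds, and $e_1\otimes e_1+e_2\otimes e_N\in\Lambda_0\setminus\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Proposition~\ref{prop:bounds} shows that $\cQ_0f\leq\cQ_\cA f$, and that equality makes $F_0$ local with this density. Conversely, let $F_0$ be local. Fix $\mu\in\RR^d$ and an exposed point $\mu^*\in\mu+K$, with affine function $\ell$. We have to show that $\cQ_\cA f(\mu)\leq\cQ_0f(\mu)$.

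\smallskip\noindent\textbf{Step 1: Microstructures confined to a layer.}
Let $J:=(\tau,1-\tau)$ with $0<\tau<\frac12$. By Jensen's inequality for $\ell$, $\cQ_0f(\mu^*)=f(\mu^*)$. By \eqref{swap} and Proposition~\ref{prop:bounds}, the lower bounds for $\Phi_f(U_J)$ and $\Phi_f(U_{I\setminus J})$ add up to the sum of these two values. So both are attained, and
\[
\Phi_f(U_J)=(1-2\tau)\cQ_0f(\mu)+2\tau f(\mu^*).
\]
Let $(v_j)\subset\cW$ be a minimizing sequence for $\Phi_f(U_J)$, with periods $L_j$. Since the lower bound holds slice by slice,
\[
\int_J\langle f(\mu+v_j)\rangle\,dt\to(1-2\tau)\cQ_0f(\mu),\qquad\int_{I\setminus J}\big\langle(f-\ell)(\mu^*+v_j)\big\rangle\,dt\to0 .
\]
For every $\delta>0$ there is $c_\delta>0$ with $(f-\ell)(\mu^*+v)\geq c_\delta|v|^p$ whenever $|v|\geq\delta$. Hence $\int_{I\setminus J}\langle|v_j|^p\rangle\,dt\to0$. Take $\chi\in C_c^\infty(I;[0,1])$ with $\chi=1$ on $J$, and put $z_j:=\chi v_j$. Then $\cA z_j=\dot\chi A_Nv_j$, and
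\[
\int_I\langle f(\mu+z_j)\rangle\,dt\to e_\tau:=(1-2\tau)\cQ_0f(\mu)+2\tau f(\mu),\qquad
\delta_j^p:=\int_I\langle|\cA z_j|^p\rangle\,dt\to0 .
\]
By coercivity, $\int_I\langle|z_j|^p\rangle\,dt$ is bounded.

\smallskip\noindent\textbf{Step 2: Stacking the layers.}
Choose integers $m=m_j\to\infty$ with $m_j\delta_j\to0$. Let $Y_0,\dots,Y_{m-1}$ be independent random points, uniformly distributed in $(0,L_j)^{N-1}$. On $(0,1)^N$, define
\[
W_j(x):=z_j(mx'+Y_i,\,mt-i)\quad\text{for }i<mt<i+1 .
\]
As $z_j$ vanishes near $t=0$ and $t=1$, the interfaces do not contribute to $\cA W_j$. Thus
\[
\EE\int f(\mu+W_j)\,dx\to e_\tau,\qquad\EE\|\cA W_j\|^p_{L^p}=(m_j\delta_j)^p\to0 .
\]
For continuous $\psi$ with $|\psi|\leq1$, the integral $\int W_j\cdot\psi\,dx$ is the arithmetic mean of $m$ independent random variables, one for each layer. They are centred because $\langle z_j(\cdot,t)\rangle=0$, and their $p$th moments are uniformly bounded. Truncating them at a level $s$ gives $\EE|\int W_j\cdot\psi\,dx|\leq sm^{-1/2}+cs^{1-p}$. So this expectation tends to zero, uniformly in $\psi$.

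Let $(\psi_k)$ be dense in the unit ball of $C([0,1]^N;\RR^d)$, and put
\[
\rho_j:=\|\cA W_j\|_{L^p}+\sum_k2^{-k}\Big|\int W_j\cdot\psi_k\,dx\Big|,\qquad\theta_j:=\EE\rho_j+\tfrac1j\to0 .
\]
For each $j$, pick a realization for which $\int f(\mu+W_j)\,dx+\theta_j^{-1/2}\rho_j$ does not exceed its expectation, which is $e_\tau+o(1)$. By \eqref{f2}, these $W_j$ are bounded in $L^p$ and $\rho_j\to0$. Hence $W_j\wto0$ and $\cA W_j\to0$ in $L^p$. Along any such sequence, $\liminf\int f(\mu+W_j)\,dx\geq\cQ_\cA f(\mu)$, by the relaxation theorem \cite[Theorem~1.1]{BFL}. Therefore $\cQ_\cA f(\mu)\leq e_\tau$, and we let $\tau\to0$.
\end{proof}

\begin{rem}
Nonlocality also occurs for frame-indifferent, isotropic energies with a single well. Let $\cA=\curl$, $N=M=3$, $p=2$ and
\[
f(F):=\max\big\{\dist(F,SO(3))^2,\ 2|F|^2-6\big\}.
\]
This vanishes exactly on $SO(3)$, and all large $F$ are exposed. The matrix $\mu:=\diag(0,1,0)$ is the midpoint of the rotations $\Id$ and $\diag(-1,1,-1)$, whose difference lies in $Z(e_1)$. Hence $\cQ_0f(\mu)=0$. The rigidity estimate $\min_{R\in SO(3)}\|\nabla v-R\|_{L^2}\leq c\|\dist(\nabla v,SO(3))\|_{L^2}$ of \cite{FJM} gives $\cQ_\cA f(\mu)>0$. So Theorem~\ref{thm:single} applies.
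\end{rem}

\begin{rem}\label{rem:exposed}
The exposed points cannot be dispensed with in Theorem~\ref{thm:single}. For $\cA=\Div$ and $M=N$, choose $a_0\in\RR^N$ and a linear map $\Theta$ such that $(a_0,\Theta a_0)$ is an invertible matrix. Let
\[
f(a,b):=\dist(a,\{\pm a_0\})^p+|b-\Theta a|^p .
\]
Testing Lemma~\ref{lem:test} with $U(t)+(\tilde a(x'),\Theta\tilde a(x'))$, where $\tilde a$ has mean zero, gives $\Phi_f(U)=\int_If^{**}(U)\,dt$. So $F_0$ is local. However, $\cQ_\cA f(0)>0=f^{**}(0)$, by the rigidity argument at the end of the proof of Proposition~\ref{prop:ex}.
\end{rem}

\section{The lower and the upper bound}\label{sec:bounds}

By Lemma~\ref{lem:U0}(ii), $\Gamma\text{-}\liminf F_\eps=+\infty$ outside $\cU_0$. Theorem~\ref{thm:main} therefore follows from the next two propositions.

\begin{prop}[lower bound]
If $\eps_j\to0^+$, $u_j\in\cU_{\eps_j}$ and $u_j\wto u$ in $L^p$, then $\liminf F_{\eps_j}(u_j)\geq F_0(u)$.
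\end{prop}

\begin{proof}
By Lemma~\ref{lem:U0}(ii), there are $\hat u_j\in\cU_{\eps_j}$ with $\hat u_j\to u$ in $L^p$. Put $z_j:=u_j-\hat u_j\wto0$. We pass to a subsequence that realizes the lower limit, generates a Young measure $\nu$ through $(z_j)$, and admits $(\tilde z_j)$ as in (E3). The sequence $(\tilde z_j)$ generates $\nu$ as well. Since $f$ is bounded below,
\begin{equation}\label{ym}
\lim_jF_{\eps_j}(u_j)\geq\int_\Omega\int f\big(x,u(x)+\mu\big)\,d\nu_x(\mu)\,dx .
\end{equation}

Let $x_0'$ be a Lebesgue point of all the functions
\[
x'\mapsto\int_I\int\psi(t,\mu)\,d\nu_{(x',t)}(\mu)\,dt,
\]
where $\psi$ is either $|\mu|^p$ or belongs to a fixed countable dense subset of $C_0(I\times\RR^d)$. We also require that $g:=f(x_0',\cdot,\cdot)$ satisfies \eqref{f0}--\eqref{f2} and that $U:=u(x_0',\cdot)\in X$. Almost every point of $\omega$ has these properties.

Let $Q_\rho\subset\omega$ be the cube of side $\rho$ centred at $x_0'$, and put $\nu^\rho_t:=\fint_{Q_\rho}\nu_{(x',t)}\,dx'$. Lemma~\ref{lem:loc} with $O=Q=Q_\rho$ shows that Lemma~\ref{lem:test} applies to $U+\tilde z_j$ on $Q_\rho\times I$. Together with (E2), this gives
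\[
\Phi(x_0',U)\leq\int_I\int g\big(t,U(t)+\mu\big)\,d\nu^\rho_t(\mu)\,dt .
\]
As $\rho\to0$, the $\nu^\rho$ converge to $\nu_{(x_0',\cdot)}$ as Young measures on $I$, and their $p$th moments converge. Integrals of nonnegative Carath\'eodory functions are lower semicontinuous under convergence of Young measures. We apply this to $c'(1+|U(t)|^p+|\mu|^p)-g(t,U(t)+\mu)$ with large $c'$, and obtain
\[
\Phi\big(x_0',u(x_0',\cdot)\big)\leq\int_I\int f\big(x_0',t,u(x_0',t)+\mu\big)\,d\nu_{(x_0',t)}(\mu)\,dt .
\]
Integration over $x_0'$ and \eqref{ym} finish the proof.
\end{proof}

\begin{prop}[upper bound]
For $u\in\cU_0$ and $\delta>0$, there are $u_\eps\in\cU_\eps$ with $u_\eps\wto u$ in $L^p$ and $\lim_{\eps\to0^+}F_\eps(u_\eps)\leq F_0(u)+\delta$.
\end{prop}

\begin{proof}
With the countable set $\{w_1=0,w_2,\dots\}\subset\cW$ from Section~\ref{sec:ex}, put
\[
\varphi_i(x'):=\int_I\big\langle f\big(x',t,u(x',t)+w_i(\cdot,t)\big)\big\rangle\,dt .
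\]
These functions are integrable, and $\min_{i\leq n}\varphi_i$ decreases to $\Phi(x',u(x',\cdot))$ as $n\to\infty$. So there is a finite measurable partition $O_1,\dots,O_n$ of $\omega$ with
\[
\sum_{i=1}^n\int_{O_i}\varphi_i\,dx'\leq F_0(u)+\delta .
\]
Let $z_\eps:=u+\sum_i\one_{O_i}w_i^\eps$. This family is $p$-equiintegrable and converges weakly to $u$. By (E2),
\[
\int_\Omega f(x,z_\eps)\,dx\to\sum_{i=1}^n\int_{O_i}\varphi_i\,dx'.
\]
The definition of $\cU_0$ and \eqref{cut}, on a cube containing $\omega$, show that $\dist(z_\eps,\cU_\eps)\to0$. Choose $u_\eps\in\cU_\eps$ with $u_\eps-z_\eps\to0$ in $L^p$, and use (E2) once more.
\end{proof}

By \eqref{f2}, these families are eventually bounded in $L^p$ uniformly in $\delta\leq1$. A diagonal argument therefore gives a recovery sequence with $\delta=0$.

\begin{rem}\label{rem:A2}
Without \eqref{A2}, the limit need not be an integral over $\omega$ at all. Let $N=3$ and $\omega=(0,1)^2$, and consider the following system for $u=(a_1,a_2)\in\CC^2\cong\RR^4$:
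\[
(\partial_3+i\partial_1)a_1=\partial_2a_1=0,\qquad(\partial_3+i\partial_2)a_2=\partial_1a_2=0 .
\]
It is elliptic, so \eqref{A1} holds, but $Z(\xi')\neq\{0\}$ exactly on the two coordinate axes. Let $f$ be the $p$th power of the distance to $\{(1,1),(-1,1),(0,-1)\}$. As in Proposition~\ref{prop:ex}, the upper $\Gamma$-limit vanishes at the constants $(0,1)$ and $(0,-1)$.

Let $u_0:=(0,1)$ for $x_2<\frac12$ and $u_0:=(0,-1)$ for $x_2>\frac12$. By \eqref{duh} and density, $\pm u_0\in\cU_0$. Along a sequence converging weakly to $u_0$ with vanishing energy, $|a_1|$ would tend to $1$ for $x_2<\frac12$ and to $0$ for $x_2>\frac12$. This is impossible, because $a_1$ does not depend on $x_2$. So the analogue of \eqref{swap} for subsets of $\omega$ fails, and there is no representation of the form $\int_\omega\Psi(x',u(x',\cdot))\,dx'$. We do not know whether the $\Gamma$-limit always exists under \eqref{A1} alone.
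\end{rem}

\begin{thebibliography}{99}

\bibitem{BFM} G.~Bouchitt\'e, I.~Fonseca and M.~L.~Mascarenhas. The Cosserat vector in membrane theory: a variational approach. \emph{J. Convex Anal.} 16:351--365, 2009.

\bibitem{BFL} A.~Braides, I.~Fonseca and G.~Leoni. $\cA$-quasiconvexity: relaxation and homogenization. \emph{ESAIM Control Optim. Calc. Var.} 5:539--577, 2000.

\bibitem{DFL} G.~Dal~Maso, I.~Fonseca and G.~Leoni. Nonlocal character of the reduced theory of thin films with higher order perturbations. \emph{Adv. Calc. Var.} 3:287--319, 2010.

\bibitem{DPR} G.~De~Philippis, L.~Palmieri and F.~Rindler. On the two-state problem for general differential operators. \emph{Nonlinear Anal.} 177:387--396, 2018.

\bibitem{FL} I.~Fonseca and G.~Leoni. \emph{Modern methods in the calculus of variations: $L^p$ spaces}. Springer, 2007.

\bibitem{FM} I.~Fonseca and S.~M\"uller. $\cA$-quasiconvexity, lower semicontinuity, and Young measures. \emph{SIAM J. Math. Anal.} 30:1355--1390, 1999.

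\bibitem{FJM} G.~Friesecke, R.~D.~James and S.~M\"uller. A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity. \emph{Comm. Pure Appl. Math.} 55:1461--1506, 2002.

\bibitem{Gr} L.~Grafakos. \emph{Classical Fourier analysis}. Third edition, Springer, 2014.

\bibitem{KK} C.~Kreisbeck and S.~Kr\"omer. Heterogeneous thin films: combining homogenization and dimension reduction with directors. \emph{SIAM J. Math. Anal.} 48:785--820, 2016. arXiv:1502.07139.

\bibitem{KR} C.~Kreisbeck and F.~Rindler. Thin-film limits of functionals on $\cA$-free vector fields. \emph{Indiana Univ. Math. J.} 64:1383--1423, 2015. arXiv:1105.3848.

\bibitem{Kr} S.~Kr\"omer. Dimension reduction for functionals on solenoidal vector fields. \emph{ESAIM Control Optim. Calc. Var.} 18:259--276, 2012. arXiv:1004.3704.

\bibitem{LR} H.~Le~Dret and A.~Raoult. The nonlinear membrane model as variational limit of nonlinear three-dimensional elasticity. \emph{J. Math. Pures Appl.} 74:549--578, 1995.

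\bibitem{Mu} F.~Murat. Compacit\'e par compensation: condition n\'ecessaire et suffisante de continuit\'e faible sous une hypoth\`ese de rang constant. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 8:69--102, 1981.

\bibitem{Ra} B.~Rai\c t\u a. Potentials for $\cA$-quasiconvexity. \emph{Calc. Var. Partial Differential Equations} 58:105, 2019.

\end{thebibliography}
\end{document}
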